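\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{ex}[lem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\hf}{\widehat{\varphi}}

\begin{document}

\title{On bi-orderable fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bi-orderable groups, fibered knots, Alexander polynomial, $q$-deformed real numbers.}

\begin{abstract}
Suppose that the Alexander polynomial of a fibered knot is irreducible and is not a polynomial in $t^k$ for any $k\geq2$.
We prove that the knot group is bi-orderable if and only if this polynomial has a positive real root.
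The order is read from a power series deforming a real eigenvector of the monodromy,
reminiscent of the $q$-deformed real numbers of arXiv:1908.04365.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{bi-orderable} if it has a total order invariant under left and right multiplication.
We study the problem of deciding which fibered knots have bi-orderable groups.

Let $\Sigma$ be a compact oriented surface of genus $g\geq1$ with one boundary component.
A homeomorphism of $\Sigma$ fixing the boundary pointwise induces an automorphism $\varphi$ of the free group
$F=\pi_1(\Sigma)$ of rank $d=2g$.
Its mapping torus has fundamental group
$$
G=F\rtimes_\varphi\Z .
$$
Denote by $\Delta(t)$ the characteristic polynomial of $\varphi$ on $H_1(\Sigma)$.
For the monodromy of a fibered knot, $G$ is the knot group and $\Delta$ is the Alexander polynomial.

Two basic results are known.
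Perron and Rolfsen~\cite{PR1} proved that $G$ is bi-orderable if \emph{all} roots of $\Delta$ are real and positive.
Clay and Rolfsen~\cite{CR} proved that, if $G$ is bi-orderable, then \emph{at least one} root is real and positive.
The first condition was relaxed in~\cite{LRR} to admit certain real-rooted factors of odd degree,
and both results were extended to classes of non-fibered knots in~\cite{CGW,CDN}.
None of these criteria applies when $\Delta$ has both a positive root and a non-real one.

We close the gap between the two conditions under the following assumption.
\begin{equation}
\label{Hyp}
\hbox{$\Delta$ is irreducible over $\Q$, and is not a polynomial in $t^k$ for any $k\geq2$.}
\end{equation}

\begin{thm}
\label{MainThm}
Assume~\eqref{Hyp}.
The group $G$ is bi-orderable if and only if $\Delta$ has a positive real root.
\end{thm}

Neither half of~\eqref{Hyp} can be dropped; see Section~\ref{ExSec}.
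The theorem shows that the groups of the knots $6_2$ and $7_6$ are bi-orderable.
These are the only prime fibered knots with at most seven crossings that escape both~\cite{PR1} and~\cite{CR}.
The reader should know that the opposite conclusion for these two knots was announced in the preprint~\cite{AM};
we return to this in Remark~\ref{AMRem}.

For closed fibers, the known sufficient condition again asks that all roots be positive~\cite{PR2}.
Our method gives the following.

\begin{thm}
\label{ClosedThm}
Let $\Delta$ be the characteristic polynomial, on first homology, of an orientation-preserving homeomorphism of a closed oriented surface.
If $\Delta$ satisfies~\eqref{Hyp} and has at least four positive real roots,
then the fundamental group of the mapping torus is bi-orderable.
\end{thm}

Our construction resembles the $q$-deformed real numbers of Morier-Genoud and Ovsienko~\cite{MGO}.
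They replace the integer matrices of a continued fraction by matrices whose entries are $q$-integers.
The deformed convergents then stabilize coefficient by coefficient, and a real number turns into a formal power series.

We work with an eigenvector of the monodromy.
A real eigenvector orders $F/F'$, but it vanishes on the commutator subgroup $F'$.
We deform the matrix of $\varphi$, and obtain by stabilization a vector of power series.
It defines a linear map on $F'/F''$, and the sign of the first nonzero coefficient is invariant under $G$.
Unlike~\cite{MGO}, we allow real exponents of $q$ and expand at $q=1$.

It remains to show that this single vector of series sees essentially all of $F'/F''$.
We deduce this from a geometric fact.
For $p\in\C^d\setminus\{0\}$, let
$$
\Omega_p=\{w\in\C^d:\ p_1w_1+\cdots+p_dw_d=0\}.
$$

\begin{prop}
\label{RigProp}
Over a punctured Zariski neighborhood of $0\in\C^d$,
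the bundle $\Omega$ has no algebraic subbundle of rank $r$ with $2\leq r\leq d-2$.
\end{prop}

This is a local counterpart of theorems of Tango~\cite{Tan} and of Glover, Homer and Stong~\cite{GHS} on projective spaces.
Our last step, from an order on homology to an order on a free group, is the argument of~\cite{PR1}.
Passing first to an infinite cover of the fiber is an idea already used for braids in~\cite{CCR,JL} and for punctured torus bundles in~\cite{JS}.

The text has five more sections.

In Section~\ref{FoxSec} we deform the matrix of the monodromy.

In Section~\ref{StabSec} we construct the deformed eigenvector.

In Section~\ref{RigSec} we prove Proposition~\ref{RigProp} and determine what the deformed eigenvector fails to see.

In Section~\ref{OrdSec} we prove the two theorems.

In Section~\ref{ExSec} we discuss examples and the cases that remain open.

\section{The $q$-deformed monodromy}\label{FoxSec}

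In this section we recall the Fox calculus~\cite{Fox} and introduce the parameter~$q$.
Throughout Sections~\ref{FoxSec}--\ref{RigSec}, except in the proof of Proposition~\ref{RigProp},
we assume~\eqref{Hyp} and that $\Delta$ has a positive root.

\subsection{Fox derivatives}

Choose a basis $a_1,\ldots,a_d$ of $F$ in which the boundary of $\Sigma$ is
$c=[a_1,a_2]\cdots[a_{d-1},a_d]$.
Then $\varphi(c)=c$.
Set
$$
A=F/F',\qquad\qquad\Lambda=\R[A]=\R[a_1^{\pm1},\ldots,a_d^{\pm1}],
$$
and write $\bar f$ for the image in $A$ of $f\in F$.
The Fox derivative $D:F\to\Lambda^d$ is determined by
$$
D(a_i)=e_i,\qquad\qquad D(ff')=D(f)+\bar f\,D(f').
$$
Let $\varepsilon:\Lambda^d\to\Lambda$ be the $\Lambda$-linear map $e_i\mapsto a_i-1$, so that $\varepsilon D(f)=\bar f-1$.
The map $D$ identifies $H_1(F';\R)$ with
$$
M=\ker\varepsilon,
$$
which is a torsion-free $\Lambda$-module of rank $d-1$.
Conjugation by $f\in F$ acts on $M$ as multiplication by $\bar f$.

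The \emph{Fox matrix} $J=(J_{ij})$ of $\varphi$ is defined by $D(\varphi(a_i))=\sum_jJ_{ij}e_j$.
The formula
$$
\hf\Big(\sum_ip_ie_i\Big)=\sum_{i,j}\varphi(p_i)\,J_{ij}\,e_j
$$
defines a semilinear automorphism of $\Lambda^d$.
It satisfies $\hf D=D\varphi$ and $\varepsilon\hf=\varphi\varepsilon$.
In particular, it restricts to the action of $\varphi$ on $M$, and fixes the vector
$$
\partial=D(c)=\sum_{i=1}^g\big((1-a_{2i})\,e_{2i-1}+(a_{2i-1}-1)\,e_{2i}\big)\in M .
$$
The coordinates of $\partial$ are coprime.
Hence every element of $\Lambda^d$ proportional to $\partial$ over the field of fractions lies in $\Lambda\partial$.

\begin{ex}
The substitution $a_1\mapsto a_1^na_2$, $a_2\mapsto a_1$ is one step of a continued fraction.
At $a_1=q$, its Fox matrix is
$$
\begin{pmatrix}1+q+\cdots+q^{n-1}&q^n\\1&0\end{pmatrix},
$$
the first factor in the matrix formula for $q$-deformed convergents in~\cite{MGO}.
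\end{ex}

\subsection{Substituting powers of $q$}

The roots of $\Delta$ are simple, different from $1$, and come in reciprocal pairs, since $\varphi$ is symplectic on $A$.
Thus there are at least two positive roots.
Let $\lambda>1$ be the largest of them, and $\mu$ the second largest.

Choose a nonzero homomorphism $\ell:A\to\R$ with $\ell\varphi=\lambda\ell$.
Its kernel is an invariant subgroup of smaller rank, so $\ell$ is injective by irreducibility of $\Delta$.
Put $q=e^h$ and define a ring homomorphism
$$
\iota:\Lambda\to\R[[h]],\qquad\qquad \iota(a)=q^{\ell(a)}\quad(a\in A).
$$
Distinct exponentials are linearly independent, so $\iota$ is injective.
Moreover,
\begin{equation}
\label{IotaEq}
\iota(\varphi(p))(h)=\iota(p)(\lambda h),\qquad p\in\Lambda .
\end{equation}
We call $J(h)=\iota(J)$ the \emph{$q$-deformed monodromy}.
Its constant term $J(0)$ is the integer matrix of $\varphi$ on $A$.

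\section{Stabilization of the deformed eigenvector}\label{StabSec}

A vector $u\in\R[[h]]^d$ defines a map
$$
\Phi_u:\Lambda^d\to\R[[h]],\qquad\qquad\Phi_u\Big(\sum_ip_ie_i\Big)=\sum_i\iota(p_i)\,u_i .
$$
Consider the $\R$-linear operator
$$
(Tu)(h)=J(h/\lambda)\,u(h/\lambda).
$$
By~\eqref{IotaEq},
\begin{equation}
\label{TEq}
\Phi_u(\hf m)(h)=\Phi_{Tu}(m)(\lambda h).
\end{equation}
We look for an eigenvector of $T$ with a positive eigenvalue.

\subsection{The classical $q$-analogue}

One eigenvector is obvious.
Let $u^\circ$ have the coordinates $(q^{\ell(a_i)}-1)/h$.
Then $\Phi_{u^\circ}=h^{-1}\iota\varepsilon$ and $Tu^\circ=\lambda u^\circ$.
This vector is of no use, because $\Phi_{u^\circ}$ vanishes on $M$.
We therefore work in the quotient
$$
\Vc=\R[[h]]^d/\,\R[[h]]\,u^\circ .
$$
The constant term of $u^\circ$ is the nonzero vector $(\ell(a_i))$, so $\Vc$ is a free module of rank $d-1$.

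The restriction of $\Phi_u$ to $M$ depends only on the class of $u$ in $\Vc$.
It vanishes only if this class is zero.
Indeed, since $\iota$ is injective, $\iota(M)$ spans the whole hyperplane annihilated by $u^\circ$ in $\R((h))^d$.

The operator $T$ acts on $\Vc$ and preserves each $h^k\Vc$.
Its characteristic polynomial on $\Vc/h\Vc$ is
$$
P(t)=\frac{\Delta(t)}{t-\lambda}.
$$
Since $T(h^ku)=\lambda^{-k}h^k\,Tu$, the Cayley--Hamilton theorem gives
\begin{equation}
\label{CHEq}
P(\lambda^kT)\,h^k\Vc\subset h^{k+1}\Vc .
\end{equation}

\subsection{The approximants}

The largest positive root of $P$ is $\mu$.
Hence $P(\lambda^k\mu)\neq0$ for every $k\geq1$.
Choose $u^{(0)}\in\Vc$ whose image in $\Vc/h\Vc$ is a nonzero eigenvector for $\mu$, and set
$$
u^{(k)}=\frac{P(\lambda^kT)}{P(\lambda^k\mu)}\;u^{(k-1)},\qquad k\geq1 .
$$

\begin{prop}
\label{StabProp}
The approximants $u^{(k-1)}$ and $u^{(k)}$ agree modulo $h^k$.
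Their limit $u\in\Vc$ is nonzero and satisfies $Tu=\mu u$.
\end{prop}

\begin{proof}
Suppose that $(T-\mu)u^{(k-1)}\in h^k\Vc$, which is true for $k=1$.
The polynomial $P(\lambda^kt)/P(\lambda^k\mu)-1$ is divisible by $t-\mu$.
Therefore $u^{(k)}-u^{(k-1)}\in h^k\Vc$.
By~\eqref{CHEq}, we also have $(T-\mu)u^{(k)}\in h^{k+1}\Vc$, and the induction continues.
The limit is congruent to $u^{(0)}$ modulo $h$, so it is nonzero.
\end{proof}

From now on, $\Phi:M\to\R[[h]]$ is the restriction of $\Phi_u$ for this limit $u$.
It is a nonzero $\R$-linear map, and by~\eqref{TEq} it satisfies
\begin{equation}
\label{PhiEq}
\Phi(pm)=\iota(p)\,\Phi(m),\qquad\qquad \Phi(\hf m)(h)=\mu\,\Phi(m)(\lambda h),
\end{equation}
for all $p\in\Lambda$ and $m\in M$.

\section{Rigidity}\label{RigSec}

In this section we first prove Proposition~\ref{RigProp}, and then use it to bound the kernel of $\Phi$.

\subsection{Three standard facts}

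Let $R$ be the local ring of a smooth complex variety of dimension $n\geq3$ at a point,
and let $U$ be the spectrum of $R$ with the closed point removed.

\begin{enumerate}
\item[(a)]
Every line bundle on $U$ is trivial, $H^0(U,\Oc)=R$, and $H^1(U,\Oc)=0$.

\item[(b)]
If an $a\times b$ matrix over $R$, with $a\geq b$, has rank less than $b$ at the closed point,
then it has rank less than $b$ on a locus of codimension at most $a-b+1$; see~\cite[Theorem 13.10]{Mat}.

\item[(c)]
Let $n\geq4$.
A vector bundle $E$ on $U$ that is trivial on the intersection of $U$ with a smooth hypersurface $y=0$ through the closed point is trivial; see~\cite{Hor}.
\end{enumerate}

Let us recall the reason for (c).
By (a) applied to the hypersurface, multiplication by $y$ is surjective on $H^1(U,E)$.
This module is finitely generated by Grothendieck's finiteness theorem, so it vanishes by Nakayama's lemma.
A frame of $E$ on the hypersurface therefore lifts to $U$.
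The determinant of the lift is an element of $R$ with no zero on the punctured hypersurface, and so it is a unit.

\subsection{Proof of Proposition~\ref{RigProp}}

Let $W\subset\Omega$ be such a subbundle; in particular $d\geq4$.
Take for $R$ the local ring of $\C^d$ at $0$.

\smallskip
\emph{Step 1: the case $r=d-2$.}
The line bundle $\Omega/W$ is trivial on $U$, which gives a surjection $f:\Omega\to\Oc$.
Since $\Oc^d/\Omega\simeq\Oc$ and $H^1(U,\Oc)=0$, the map $f$ extends to $\Oc^d$.
It is then given by a vector $(f_1,\ldots,f_d)\in R^d$.
The $d\times2$ matrix with columns $(p_i)$ and $(f_i)$ has rank $2$ on $U$, and rank at most $1$ at the origin.
This contradicts (b).

\smallskip
\emph{Step 2: $W$ is not trivial on $U$.}
Otherwise a frame of $W$ is a $d\times r$ matrix over $R$ of rank $r$ on $U$.
Each column $w$ satisfies $\sum p_iw_i=0$, and the linear terms of this identity give $w(0)=0$.
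As $r\geq2$, this again contradicts (b).

\smallskip
\emph{Step 3: a linking number.}
Assume now $2\leq r\leq d-3$.
Fix the standard Hermitian product on $\C^d$.
For a nonzero vector $v\in\C^d$, put
$$
Y=\{p\neq0:\ v\perp W_p\},\qquad\qquad Y'=\{p\neq0:\ v\in W_p\}.
$$
These sets are disjoint.
They are the zero sets of algebraic sections of $W^*$ and of $\Oc^d/W$, respectively.
As $v$ varies, these sections span all the fibers.
By Sard's theorem, we can choose $v$ so that both are transverse to the zero section.
Then $Y$ and $Y'$ are smooth of dimensions $d-r$ and $r$, or empty.

Let $S$ be a small sphere centered at $0$, transverse to $Y$ and $Y'$.
Over $S$, split the trivial bundle orthogonally:
$$
\C^d=W\oplus Q\oplus L,\qquad\qquad W\oplus Q=\Omega .
$$
Pull back Thom forms of $W$, $Q$ and $L$ by the three components of $v$.
This gives closed forms $\alpha_W,\alpha_Q,\alpha_L$ on $S$, of degrees $2r$, $2(d-1-r)$ and $2$.
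The three components have no common zero.
Thus $\alpha_W\wedge\alpha_Q\wedge\alpha_L=0$, provided the Thom forms are supported close enough to the zero sections.
On the sphere we can write $\alpha_W=d\beta_W$ and $\alpha_L=d\beta_L$.
Stokes' theorem for $\beta_W\wedge\alpha_Q\wedge\beta_L$ gives
\begin{equation}
\label{LinkEq}
\int_S\beta_W\wedge(\alpha_Q\wedge\alpha_L)=\int_S(\alpha_W\wedge\alpha_Q)\wedge\beta_L .
\end{equation}

Up to sign, both sides are linking numbers; see~\cite[\S17]{BT}.
On the left, $\alpha_W$ is dual to $Y\cap S$, and $\alpha_Q\wedge\alpha_L$ is dual to $Y'\cap S$.
On the right, $\alpha_W\wedge\alpha_Q$ and $\alpha_L$ are dual to the intersections of $S$ with
$$
\{p:\ v\perp\Omega_p\}=\C\bar v
\qquad\hbox{and}\qquad
\{p:\ v\in\Omega_p\}=\Big\{p:\ \sum p_iv_i=0\Big\},
$$
both cut out transversally.
These are a line and a complementary hyperplane, so the right-hand side of~\eqref{LinkEq} is $\pm1$.
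Consequently, $Y\cap S$ and $Y'\cap S$ have linking number $\pm1$.

\smallskip
\emph{Step 4: conclusion.}
It follows that the closures $\overline Y$ and $\overline{Y'}$ contain $0$.
They meet there with intersection multiplicity $1$, because this multiplicity is the linking number~\cite[\S19.2]{Ful}.
An intersection multiplicity is at least the product of the multiplicities of the two varieties~\cite[Corollary 12.4]{Ful}.
Hence $\overline Y$ has multiplicity $1$ at the origin, that is, it is smooth there.

The derivative of the section defining $Y$ identifies $W^*|_Y$ with the normal bundle of $Y$.
The latter extends over the smooth point $0$, so it is trivial near $0$.
Now $\dim\overline Y=d-r\geq3$.
Apply (c) along a chain of smooth germs from $\overline Y$ up to $\C^d$, each a hypersurface in the next.
We find that $W^*$ is trivial on $U$, contrary to Step 2.
\qed

\subsection{Invariant subspaces}

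The automorphism $\varphi$ acts on the torus $\mathbb T=\mathrm{Hom}(A,\C^*)$.
The second half of~\eqref{Hyp} is needed only for the next lemma.

\begin{lem}
\label{TorusLem}
Every $\varphi$-invariant algebraic subset $Z\subsetneq\mathbb T$ is finite.
\end{lem}

\begin{proof}
We first show that $\lambda^m$ has degree $d$ for every $m\geq1$.
Let $e$ be the degree of $\lambda$ over the real field $\Q(\lambda^m)$.
The conjugates of $\lambda$ over this field all have modulus $\lambda$, and their product is real.
Therefore $\lambda^e\in\Q(\lambda^m)$.
Comparing degrees, we see that $\lambda^e$ generates this field and has degree $d/e$.
Then $\Delta$ is a polynomial in $t^e$, and so $e=1$.
Thus every power of $\varphi$ has an irreducible characteristic polynomial.

Suppose that $0<\dim Z=k<d$.
By the theorem of Bieri and Groves~\cite{BG}, the tropicalization of $Z$ is a finite union of rational polyhedral cones in $\mathrm{Hom}(A,\R)$, of dimension $k$.
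It is $\varphi$-invariant, so $\varphi$ permutes the linear spans of its $k$-dimensional cones.
Some power of $\varphi$ then preserves a rational subspace of dimension $k$, which is impossible.
\end{proof}

Extend $\hf$ to $\C(A)^d$, where $\C(A)$ is the field of fractions of $\C[A]$.

\begin{lem}
\label{InvLem}
The hyperplane $\ker\varepsilon\subset\C(A)^d$ contains no $\hf$-invariant subspace of dimension $r$ with $2\leq r\leq d-2$.
\end{lem}

\begin{proof}
Let $w\in\bigwedge^r\C[A]^d$ be a Pl\"ucker vector of such a subspace, with coprime coordinates.
Then $\hf w$ is proportional to $w$ and also has coprime coordinates, so it is a unit multiple of $w$.
The ideal generated by the coordinates of $w$ is therefore $\varphi$-invariant.
By Lemma~\ref{TorusLem}, its zero set is finite.

The functions $p_i=a_i-1$ identify $\mathbb T$ with a Zariski neighborhood of $0\in\C^d$, and $\ker\varepsilon$ with $\Omega$.
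Outside a finite set, $w$ is a nonzero decomposable $r$-vector, and it defines a subbundle of $\Omega$ of rank $r$.
This contradicts Proposition~\ref{RigProp}.
\end{proof}

\begin{prop}
\label{KerProp}
The kernel of $\Phi$ is contained in $\Lambda\partial$.
\end{prop}

\begin{proof}
By~\eqref{PhiEq}, the kernel is a $\hf$-invariant submodule of $M$.
The quotient is nonzero and torsion-free, because $\iota$ is injective and $\R[[h]]$ is a domain.
Hence the span $W$ of the kernel over $\C(A)$ is an invariant subspace of dimension at most $d-2$.
By Lemma~\ref{InvLem}, $\dim W\leq1$.

If $\dim W=1$, then $d\geq4$.
If in addition $\partial\notin W$, then $W+\C(A)\partial$ is an invariant plane, which Lemma~\ref{InvLem} excludes.
So every element of the kernel is proportional to $\partial$.
\end{proof}

\section{From series to orders}\label{OrdSec}

An order on a real vector space will always be total, and compatible with addition and with multiplication by positive scalars.

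\subsection{Lifting an order from homology}

The following lemma is the argument of~\cite{PR1}, in a form that allows infinite rank.

\begin{lem}
\label{LiftLem}
Let $N$ be a free normal subgroup of a group $H$.
If $H/N$ is bi-orderable and $V=H_1(N;\R)$ has an $H$-invariant order, then $H$ is bi-orderable.
\end{lem}

\begin{proof}
We first order the tensor product of two ordered real vector spaces $V$ and $V'$.
A nonzero ordered space of finite dimension is lexicographic.
It thus has a nonzero linear form, unique up to a positive factor, that is nonnegative on positive vectors.
Call it the \emph{leading form}.
For $0\neq z\in V\otimes V'$, let $V_z$ be the smallest subspace with $z\in V_z\otimes V'$, and let $\psi$ be its leading form.
Then $(\psi\otimes1)z\neq0$ by minimality.
Declare $z$ positive if this vector of $V'$ is positive.

Let $z$ and $z'$ be positive, and let $\psi$ be the leading form of $V_z+V_{z'}$.
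On each of $V_z$ and $V_{z'}$, it restricts either to zero or to a leading form, and not to zero on both.
Hence $(\psi\otimes1)(z+z')>0$.
So $\psi$ restricts to a leading form of $V_{z+z'}$, and $z+z'$ is positive.
We have obtained an order, invariant under the order-preserving automorphisms of $V$ and $V'$.
By induction, every $V^{\otimes k}$ has an $H$-invariant order.

Let $N=N_1\supset N_2\supset\cdots$ be the lower central series.
By the theorems of Magnus and Witt~\cite[Chapter 5]{MKS}, its intersection is trivial,
and $N_k/N_{k+1}$ embeds equivariantly in $V^{\otimes k}$.
Declare an element of $H\setminus N$ positive if its image in $H/N$ is positive.
Declare an element of $N_k\setminus N_{k+1}$ positive if its image in $V^{\otimes k}$ is positive.
The positive elements form a conjugation-invariant semigroup containing exactly one of $f$ and $f^{-1}$ for each $f\neq1$.
This defines a bi-order.
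\end{proof}

\subsection{Proof of Theorem~\ref{MainThm}}

The necessity of a positive root is the theorem of Clay and Rolfsen~\cite{CR}.

Conversely, assume that $\Delta$ has a positive root.
We apply Lemma~\ref{LiftLem} to the free normal subgroup $F'$ of $G$.
The quotient $G/F'=A\rtimes\Z$ is bi-orderable: compare the $\Z$-coordinates first, and order $A$ by $\ell$.
It remains to order $M=H_1(F';\R)$.

Call a nonzero power series positive if its first nonzero coefficient is positive.
Let $0\neq m\in M$.
\begin{enumerate}
\item
If $\Phi(m)\neq0$, give $m$ the sign of $\Phi(m)$.
\item
If $\Phi(m)=0$, then $m=p\,\partial$ with $0\neq p\in\Lambda$, by Proposition~\ref{KerProp}.
Give $m$ the sign of $\iota(p)$.
\end{enumerate}
This is an order on the real vector space $M$.

An element $a\in A$ multiplies the relevant series by $q^{\ell(a)}=1+O(h)$.
By \eqref{IotaEq}, \eqref{PhiEq} and the equality $\hf\partial=\partial$,
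the map $\hf$ replaces $h$ by $\lambda h$ and multiplies the series by $\mu$ or by $1$.
None of these operations changes the sign.
The order is thus $G$-invariant, and $G$ is bi-orderable.
\qed

\subsection{Proof of Theorem~\ref{ClosedThm}}

After an isotopy, the homeomorphism fixes a disk pointwise.
Removing this disk, we are in the previous setting, with the same $\Delta$.
The group of the closed surface is $\pi=F/\langle\!\langle c\rangle\!\rangle$.
Its commutator subgroup $\pi'$ has infinite index, so it is free, and $H_1(\pi';\R)=M/\Lambda\partial$.

There are at least two reciprocal pairs of positive roots, whence $\mu>1$.
By~\eqref{PhiEq},
$$
\Phi(\partial)(h)=\mu\,\Phi(\partial)(\lambda h).
$$
Since $\mu\lambda^k\neq1$ for all $k\geq0$, this forces $\Phi(\partial)=0$.
By Proposition~\ref{KerProp}, the map $\Phi$ embeds $M/\Lambda\partial$ in $\R[[h]]$.
The induced order is invariant as before, and Lemma~\ref{LiftLem} applies to $\pi'\subset\pi\rtimes\Z$.
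\qed

\section{Examples}\label{ExSec}

\subsection{The knots $6_2$ and $7_6$}

Both knots are fibered of genus two, and
$$
\Delta_{6_2}=t^4-3t^3+3t^2-3t+1,\qquad\qquad
\Delta_{7_6}=t^4-5t^3+7t^2-5t+1 .
$$
In terms of $s=t+t^{-1}$, the roots are given by
$$
s=\frac{3\pm\sqrt5}{2}\qquad\hbox{and}\qquad s=\frac{5\pm\sqrt5}{2},
$$
respectively.
In each case, one value of $s$ exceeds $2$ and the other lies in $(0,2)$.
So there are two positive roots $\lambda^{\pm1}$ and two non-real roots $\zeta^{\pm1}$ on the unit circle.
Neither polynomial has a rational root.
A factorization into rational quadratics would keep $\zeta$ and $\zeta^{-1}$ together, making $s$ rational.
Thus~\eqref{Hyp} holds, and both knot groups are bi-orderable.

\begin{rem}
\label{AMRem}
This contradicts the statement announced in~\cite{AM}, whose proof we have not examined.
Note that in genus two our argument uses only Step~1 of the proof of Proposition~\ref{RigProp}.

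Note also that the order cannot be found from the lower central series of $F$.
On the quotient $F'/[F,F']=\bigwedge^2A$, the monodromy has eigenvalues $1$, $1$ and $\lambda^{\pm1}\zeta^{\pm1}$.
The image of $\varphi-1$ there is an invariant lattice of rank four with no real eigenvalue, so it has no invariant order.
This is no obstruction for $G$: it only shows that $[F,F']$ is not convex in our order.
\end{rem}

\subsection{The role of the assumption}

\begin{ex}
(a) The connected sum of the trefoil and the figure-eight knot is fibered, with
$\Delta=(t^2-t+1)(t^2-3t+1)$.
This polynomial has positive roots and is not a polynomial in $t^k$.
The group contains the trefoil group, so it is not bi-orderable.

(b) The $(3,1)$-cable of the figure-eight knot is fibered, with $\Delta=t^6-3t^3+1$.
This polynomial has positive roots.
It is irreducible, because $\frac{3+\sqrt5}{2}$ is not a cube in $\Q(\sqrt5)$.
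The group of the cable space contains a non-central element whose cube is central.
This cannot happen in a bi-orderable group.
\end{ex}

Two cases are not settled here.
The first is that of fibered knots for which~\eqref{Hyp} fails and $\Delta$ has some, but not all, roots positive.
The second is that of closed fibers of genus at least two with exactly two positive roots.

\end{document}
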